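\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Sm}{{\mathcal S}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\zid}{z^{\mathrm{id}}}
\newcommand{\At}{A^{(2)}_{2\ell}}

\begin{document}

\title[Convergence of form factor series]{Convergence of form factor series in
non-simply-laced affine Toda field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
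The series built from the free field form factors are shown to converge at all
distances in every non-simply-laced affine Toda field theory, including the
Bullough--Dodd model, for all real couplings. The two-point functions of the
exponential operators and their descendants are tempered. The real exponentials
satisfy polynomial energy bounds, so their multipoint series converge too. The
proof uses the screening currents of the deformed $\W$--algebra to embed the
space of particles isometrically into a bosonic Fock space.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that the form factor expansions of correlation functions
converge in the non-simply-laced affine Toda field theories with real coupling.
These theories are attached to the dual pairs
$$
(B_\ell^{(1)},A_{2\ell-1}^{(2)}),\quad (C_\ell^{(1)},D_{\ell+1}^{(2)}),\quad
(F_4^{(1)},E_6^{(2)}),\quad (G_2^{(1)},D_4^{(3)})
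$$
and to the self-dual algebras $\At$. The case $A_2^{(2)}$ is the Bullough--Dodd
model. Their $S$--matrices can be found in \cite{AFZ,DGZ,CDS,O}.

In the bootstrap approach \cite{Sm} an operator is specified by its form factors
$F_{a_1\ldots a_n}(\theta_1,\ldots,\theta_n)$. Its two-point function at distance
$t$ is then defined as
\begin{equation}\label{series}
\sum_{n\geq0}\frac1{n!}\sum_{a_1,\ldots,a_n}\int_{\R^n}
|F_{a_1\ldots a_n}(\theta)|^2\,e^{-t\sum_jM_{a_j}\cosh\theta_j}
\prod_j\frac{d\theta_j}{2\pi}.
\end{equation}
The convergence of such series is an old problem. An $n$--particle form factor is
a sum of products of about $n^2$ factors, and the obvious estimates do not give
convergence even for large $t$. Kozlowski \cite{Ko} solved the problem for the
sinh-Gordon model, by potential theory and Riemann--Hilbert analysis. According to
\cite{Ko}, the only earlier result was an unpublished one of Smirnov on the
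Lee--Yang model. The estimate of \cite{Ko} is not uniform as $t\to0$, so it does
not give the expected power bound at short distances. The operator-algebraic
construction of Lechner \cite{Le} avoids the series, but it requires an
$S$--matrix without poles in the physical strip. All the theories listed above
have such poles, and we know of no convergence result for any of them.

We consider the form factors given by the free field method of Lukyanov
\cite{Lu1}, that is, the averages of products of generating fields of a deformed
$\W$--algebra. They were introduced for $A_\ell^{(1)}$ in \cite{Lu2} and for the
Bullough--Dodd model in \cite{BL}. The extension to general affine Toda theories
was proposed by Frenkel and Reshetikhin \cite{FR}, and descendant operators were
included in the method by Feigin and Lashkevich \cite{FL}.

We prove that for all these operators the series \eqref{series} converges for
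every $t>0$, and grows at most like a power of $1/t$ as $t\to0$
(Theorem~\ref{two}). For the real exponentials we also obtain polynomial energy
bounds (Theorem~\ref{energy}), which imply the convergence of all time-ordered
Euclidean multipoint series. We do not prove local commutativity, and we do not
determine the exact short distance exponents.

The idea that the space of particles sits unitarily inside a free field space is
not ours. It is the postulate behind angular quantization \cite{Lu1,BL} and the
vertex operator approach to lattice models \cite{JM}. We prove a precise form of
it. The input is the cancellation of poles which expresses the commutativity of
the generating fields with the screening operators of \cite{FR}. (For other
identities between form factors obtained from screening currents, see
\cite{LP}.) It implies that for one value of the zero modes all form factors
vanish, as they should for the identity operator. Hence a certain Gram matrix
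consists of delta-functions only, and we get an isometry. The form factors of
other operators are very close to the coefficients of a coherent vector with
respect to this isometry, and Bessel's inequality bounds them.

Here is the plan of the paper. In Sect.~2 we set up the free field formalism. In
Sect.~3 we prove the vanishing of form factors. In Sect.~4 we introduce the Fock
space and use its positivity to construct a field for each particle. In Sect.~5 we
define the form factors, state the main theorems and prove the isometry. Sect.~6
contains the estimates. The explicit formulas on which the construction rests are
collected in Appendix A.

\section{Deformed Cartan matrices and free fields}

\subsection{Notation}

Consider a root system of type $B_\ell$, $C_\ell$ ($\ell\geq2$), $F_4$ or $G_2$.
We number the nodes along the Dynkin diagram, so that the first simple root is
long for $B_\ell$ and short otherwise. Let $r=3$ for $G_2$ and $r=2$ in the other
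cases. Put $r_a=1$ for short and $r_a=r$ for long simple roots. For adjacent nodes
put $I_{ab}=r$ if $a$ is short and $b$ is long, and $I_{ab}=1$ otherwise. In type
$\At$ put $r_a=1$ for $a=1,\ldots,\ell$, and $I_{ab}=1$ if $|a-b|=1$ or
$a=b=\ell$. All remaining $I_{ab}$ are zero.

The coupling is described by two numbers $\xi,\eta>0$ such that
$$
rh^\vee\xi+h\eta=\pi,\qquad\text{or}\qquad(2\ell+1)(\xi+\eta)=\pi\ \text{ for }\At.
$$
Here $h$ and $h^\vee$ are the Coxeter and dual Coxeter numbers. Set
$\xi_a=r_a\xi$, $u_a=\xi_a+\eta$, and
$$
C_{ab}(k)=2\cosh(u_ak)\,\delta_{ab}-\frac{\sinh I_{ab}\xi k}{\sinh\xi k}.
$$
This is the two-parameter Cartan matrix of \cite{FR} at $q=e^{\xi k}$,
$t=e^{-\eta k}$. The matrix $\sinh(\xi_ak)C_{ab}(k)$ is symmetric. In estimates,
$c$ and $C$ denote positive constants which may depend on the coupling but not on
the number of particles.

\subsection{Fields}

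A {\em field} is a polynomial in the commuting symbols $Y_a(x)^{\pm1}$ and
$Y_a^{(n)}(x)$, where $x\in\C$ and $n\geq1$. The numbers $x$ which occur in it are
its {\em points}. Every field is a linear combination of {\em monomials}
$m=\prod Y_a(x)^{e}$, $e=\pm1$, and of their derivatives with respect to the
points.

A {\em background} is a collection $y=(y_a)$ of functions which are holomorphic
and non-zero near the points in question. We write $X[y]$ for the value of the
field $X$ at $Y_a=y_a$. A family of fields is called holomorphic or meromorphic if
all its values are. Let $X(\theta)$ be the field $X$ with all points shifted by
$\theta$. Let $\iota$ be the antilinear involution of the algebra of fields given
by $\iota Y_a(x)=Y_a(\bar x)^{-1}$. Put
$$
A_b(x)=Y_b(x+iu_b)Y_b(x-iu_b)\prod_a\prod_{s=1}^{I_{ab}}
Y_a\big(x+i(I_{ab}+1-2s)\xi\big)^{-1}.
$$
A meromorphic background $g$ is {\em neutral} if $A_b(x)[g]\equiv1$ for all $b$.

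For each node $a$ we need a field $T_a$ with the following properties.

\smallskip
\noindent{\bf(F1)} $\iota T_a=T_a$ and
$T_a=Y_a(\frac{i\pi}2)+T_a^\circ+Y_a(-\frac{i\pi}2)^{-1}$, where the points of
$T_a^\circ$ lie on the open segment $(-\frac{i\pi}2,\frac{i\pi}2)$. We call these
summands the {\em top}, {\em interior} and {\em bottom} parts.

\smallskip
\noindent{\bf(F2)} $T_a(\theta)[gy]=g_a(\theta+\frac{i\pi}2)\,T_a(\theta)[y]$ for
every neutral $g$.

\smallskip
Appendix A gives such fields explicitly for $a=1$, and also for $a=\ell$ in type
$B_\ell$. We call them {\em basic}. A basic field is a combination of monomials,
each of which is the top part times a product of factors $A_b(is)^{-1}$ with
$-\pi/2<s<\pi/2$. The other fields $T_a$ will be constructed in Sect.~4.

In particular, $Y_1(\frac{i\pi}2)Y_1(-\frac{i\pi}2)$ is a product of such factors
$A_b(is)$, and every node $b$ occurs in it. Let $v_b(k)$ be the sum of $e^{sk}$
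over the factors with the node $b$. Then
\begin{equation}\label{pf}
\sum_bC_{ab}(k)v_b(k)=2\cosh(\pi k/2)\,\delta_{a1}.
\end{equation}
At $k=i$ the right hand side vanishes, the matrix $C(i)$ is real, and
$\re v_b(i)>0$. Hence the positive numbers $M_a=\sin\xi_a\cdot\re v_a(i)$ satisfy
\begin{equation}\label{mass}
\sum_aM_aC_{ab}(i)=0.
\end{equation}
Up to a common factor, they are the masses of the particles.

\subsection{Contractions}

Consider the real symmetric matrix
$$
\Gamma_{ab}(k)=\frac{2\sinh(\eta k)\sinh(\xi_ak)}{k\sinh\pi k}
\,\big(C(k)^{-1}\big)_{ab},\qquad k\in\R.
$$

\begin{lem}\label{gamma}
$\Gamma(k)$ is even, continuous and positive definite, and
$\Gamma(k)=|k|^{-1}e^{-\pi|k|}\big(1+O(e^{-c|k|})\big)$ as $|k|\to\infty$.
\end{lem}

\begin{proof}
The symmetric matrix $B_{ab}=k^{-1}\sinh(\xi_ak)C_{ab}(k)$ has non-positive
entries off the diagonal. With $v=v(k)$ we have, for $x\in\R^\ell$,
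$$
x^TBx=\sum_a(Bv)_a\frac{x_a^2}{v_a}
+\sum_{a<b}|B_{ab}|v_av_b\Big(\frac{x_a}{v_a}-\frac{x_b}{v_b}\Big)^2.
$$
By \eqref{pf} and the connectedness of the diagram, $B$ is positive definite.
Hence so is $\Gamma(k)$. Since $(I_{ab}-1)\xi<u_b$, we have
$C_{ab}(k)e^{-u_b|k|}=\delta_{ab}+O(e^{-c|k|})$, which gives the asymptotics.
\end{proof}

For $0<\im x<2\pi$ put
$$
R_{ab}(x)=\exp\Big(-\int_\R\Gamma_{ab}(k)e^{ik(x-i\pi)}dk\Big).
$$
These functions have no zeros or poles in the strip, and
$$
R_{ab}(x)=R_{ba}(x)=R_{ab}(2\pi i-x)=\overline{R_{ab}(-\bar x)}.
$$
By Lemma~\ref{gamma} they extend holomorphically to a slightly wider strip. The
only zeros there are simple zeros of $R_{aa}$ at $0$ and $2\pi i$, and
\begin{equation}\label{kappa}
R_{aa}(x)\sim-ix/\kappa_a\quad(x\to0),\qquad\kappa_a>0.
\end{equation}

The {\em contraction} of the monomials $m=\prod Y_a(x)^e$ and
$m'=\prod Y_b(x')^{e'}$ is
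$$
(m|m')=\prod R_{ab}(x-x')^{ee'}.
$$
The standard integral
$$
\int_\R\frac{\cosh\alpha k-\cosh\beta k}{k\sinh\pi k}e^{ikx}dk
=\log\frac{\cosh x+\cos\beta}{\cosh x+\cos\alpha}
$$
gives
\begin{equation}\label{YA}
\big(Y_a(x)|A_b(w)^{-1}\big)=\big(A_b(w)^{-1}|Y_a(x)\big)=S_a(x-w)^{\delta_{ab}},
\qquad S_a(x)=\frac{\cosh x-\cos(\xi_a-\eta)}{\cosh x-\cos u_a}.
\end{equation}
These equations continue $R_{ab}$ meromorphically to $\C$. They also show that all
its zeros and poles are purely imaginary, and that $R_{ab}^{\pm1}$ is bounded at
infinity in each horizontal strip.

Define $m*m'=(m|m')\,mm'$. For any field $X$, the value $(X*m')[y]$ is then
defined as $m'[y]$ times the value of $X$ on the background
$y_a(x)\,(Y_a(x)|m')$, and similarly for $m*X$. Differentiating with respect to
the points, we extend $*$ to an associative product of fields in general position.
The product $X(\theta)*X'(\theta')$ is meromorphic, and
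$\iota(X*X')=\iota X'*\iota X$.

Put $\Sm_{ab}(x)=R_{ab}(x)/R_{ab}(-x)$. This is the $S$--matrix of the theory, in
the integral form of \cite{O} (see also \cite[Sect.~8.1]{FR}). It is holomorphic
and of modulus one on the real line. By \eqref{YA}, the background
$g_b(x)=\Sm_{ab}(x-w)$ is neutral. Applying (F2) twice, we obtain
\begin{equation}\label{exch}
T_a(\theta)*T_b(\theta')=\Sm_{ab}(\theta-\theta')\,T_b(\theta')*T_a(\theta).
\end{equation}
Property (F2), and hence \eqref{exch}, also holds for the three parts of $T_a$
separately.

A product of several fields $T_{a_j}(\theta_j)$, or of their parts, can have poles
only along hyperplanes $\theta_j-\theta_l=\text{const}\in i\R$. At a generic point
of such a hyperplane, \eqref{exch} allows us to make the two factors adjacent.
Therefore {\em the order of the pole is at most its order in the product of these
two factors alone}.

\section{Screening currents and the identity operator}

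\subsection{Cancellation of poles}

Put
$$
\sigma_a(x)=\frac{\sinh\frac12(x+i\xi_a)}{\sinh\frac12(x-i\xi_a)},
\qquad\text{so that}\qquad
\frac{\sigma_a(x-i\eta)}{\sigma_a(x+i\eta)}=S_a(x).
$$
For a monomial $m$, let $m^a(\gamma)=\prod\sigma_a(x-\gamma)^e$, where the product
is over the factors $Y_a(x)^e$ of $m$ with the given node $a$. This is the
contraction of $m$ with a screening current. The next lemma is the commutativity
with the screening operators $S_a^-$ of \cite{FR}, in the form that we need. It is
verified in Appendix A.

\begin{lem}\label{screen}
Let $\sum c_mm$ be a basic field, let $a$ be a node, and let $\xi\neq\eta$. The
poles of the functions $c_mm^a(\gamma)$ on $\C/2\pi i\Z$ are simple, and they
split into pairs with opposite residues. Each pair consists of a pole at
$w+i\eta$ for a monomial $m$ and a pole at $w-i\eta$ for the monomial
$mA_a(w)^{-1}$.
\end{lem}

\subsection{Vanishing of form factors}

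Since $C(0)$ is invertible, we can fix a constant background $\zid$ with
$|\zid_a|=1$ such that
$$
A_a[\zid]=\exp\big(-2i\eta-iC_{aa}(0)\xi_a\big),\qquad a=1,\ldots,\ell.
$$
Call a field {\em derived} if it is obtained from a non-empty product of shifted
basic fields by taking Laurent coefficients in the shifts, possibly several
times. Basic fields are derived, and $\iota$ preserves the class of derived
fields.

\begin{prop}\label{vanish}
If $n\geq1$ and $X_1,\ldots,X_n$ are derived fields, then
$$
\big(X_1(\theta_1)*\cdots*X_n(\theta_n)\big)[\zid]=0
$$
as a meromorphic function.
\end{prop}

\begin{proof}
It suffices to consider basic fields $T_{b_1},\ldots,T_{b_n}$ and distinct real
$\theta_j$. By continuity we may assume that $\xi\neq\eta$. Write the product as
$\sum C_mm$, where $m=m_1\cdots m_n$ and $m_j$ is a monomial of
$T_{b_j}(\theta_j)$.

Fix $a$. When $m_j$ is replaced by $m_jA_a(w)^{-1}$, its contraction with a factor
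$Y_a(x)$ of another $m_l$ is multiplied by $S_a(x-w)$. When $\gamma$ moves from
$w+i\eta$ to $w-i\eta$, the function $\sigma_a(x-\gamma)$ is divided by
$S_a(x-w)$. Hence the conclusion of Lemma~\ref{screen} holds for $\sum C_mm$.

Let $z$ be obtained from $\zid$ by multiplying the $a$th component by
$e^{i\xi_a}$. Then $A_a[z]=e^{-2i\eta}$. Therefore the residues of the periodic
function
$$
e^\gamma\sum_mC_m\,m[z]\,m^a(\gamma)
$$
cancel in pairs. This function tends to zero as $\re\gamma\to-\infty$. So the
constant term of its expansion in $e^{-\gamma}$ at $+\infty$ is zero. There
$$
\sigma_a(x-\gamma)=e^{-i\xi_a}\big(1-2i\sin\xi_a\cdot e^{x-\gamma}+\cdots\big).
$$
We conclude that
\begin{equation}\label{ward}
\sum_mC_m\,m[\zid]\,p_a(m)=0,
\end{equation}
where $p_a(m)$ is the sum of $\pm e^x$ over the factors $Y_a(x)^{\pm1}$ of $m$.

Now $p_a(A_b(w))=e^wC_{ab}(i)$. By \eqref{mass}, the sum $\sum_aM_ap_a(m)$ is the
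same for all $m$, namely $i\sum_jM_{b_j}e^{\theta_j}\neq0$. Multiplying
\eqref{ward} by $M_a$ and summing over $a$, we get $\sum C_mm[\zid]=0$.
\end{proof}

\section{The fundamental fields}

\subsection{The Fock space}

Let $\h$ be the Hilbert space of functions $h:\R\to\C^\ell$ with the norm
$\|h\|^2=\int h^*\Gamma h\,dk$. Let $\FF$ be the symmetric Fock space over $\h$.
Inner products are antilinear in the first argument. The exponential vectors
satisfy $\langle\Exp h,\Exp h'\rangle=e^{\langle h,h'\rangle}$.

Let $\phi_{a,x}(k)$ be $e^{-ikx}$ times the $a$th basis vector. For
$|\im x|<\pi/2$ it belongs to $\h$ and depends holomorphically on $x$, and
$$
\langle\phi_{a,x},\phi_{b,x'}\rangle=-\log R_{ab}(\bar x+i\pi-x').
$$
For a background $y$ and a monomial $m=\prod Y_a(x)^e$ with points in this open
strip, put
$$
J_ym=m[y]\,\Exp\Big(\sum e\,\phi_{a,x}\Big).
$$
Extend $J_y$ to fields by linearity and differentiation. Then
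\begin{align}
\langle\Exp h,J_yX\rangle&=X[ye^{f}],\qquad
\text{where }f_a(x)=\langle h,\phi_{a,x}\rangle,\label{coh}\\
\langle J_zX,J_zX'\rangle&=\big((\iota X)(i\pi)*X'\big)[z],\qquad
\text{if $z$ is constant and $|z_a|=1$.}\label{gram}
\end{align}
Formula \eqref{coh} also shows that $J_y$ is well defined.

Call $f=(f_a)$ {\em admissible} if it is holomorphic and $O(e^{-|\re x|})$ in the
closed strip $|\im x|\leq3\pi/4$. By Lemma~\ref{gamma},
$\Gamma(k)^{-1}\leq C(1+|k|)e^{\pi|k|}$. The Plancherel theorem then shows that an
admissible $f$ corresponds, as in \eqref{coh}, to a vector $h$ with
\begin{equation}\label{hnorm}
\|h\|^2\leq C\sum_\pm\int_\R|f(x\pm3\pi i/4)|^2dx.
\end{equation}
Polynomials multiplied by $e^{-x^2}$ are admissible, and they interpolate
arbitrary finite jets. Hence a field which vanishes on $\zid e^f$ for all
admissible $f$ is zero.

\begin{lem}\label{null}
A derived field whose points all satisfy $|\im x|<\pi/2$ is zero.
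\end{lem}

\begin{proof}
For such a field $X$ we have $\|J_{\zid}X\|^2=0$, by \eqref{gram} and
Proposition~\ref{vanish}. Now apply \eqref{coh}.
\end{proof}

\subsection{Fusion}

Write $Y_a[d]=Y_a(\frac{i\pi}2-id)$, and call $d$ the {\em depth} of this factor.

\begin{lem}\label{fusion}
Let $0<d<\pi$. Suppose that each term of $T_1$ is of one of the following kinds:
{\em(a)} all its depths are less than $d$; {\em(b)} all its depths are greater
than $d/2$; {\em(c)} it equals $Y_b[d/2]\,Y_1[d]^{-1}$, for one fixed node $b$.
Put
$$
\Phi(\zeta)=T_1\Big(\frac{id+\zeta}2\Big)*T_1\Big(-\frac{id+\zeta}2\Big).
$$
If {\em(c)} does not occur, then $\Phi$ is holomorphic at $\zeta=0$. Otherwise it
has a simple pole, and the residue is a non-zero multiple of a field $T_b$
satisfying {\em(F1)} and {\em(F2)}.
\end{lem}

\begin{proof}
The points of a term of kind (a) in the first factor lie above all points of the
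second factor, by an amount in $(0,2\pi)$. So this term contributes no pole. A
term of kind (b) contributes only points with $\im x<\pi/2$. The term (c) gives a
pole only together with the top part of the second factor. By \eqref{kappa} this
pole is simple, with residue $i\kappa_1R_{b1}(id/2)\,Y_b(\frac{i\pi}2)$.

Since $\iota\Phi(\zeta)=\Phi(-\bar\zeta)$, the coefficient $X_n$ of $\zeta^{-n}$
satisfies $\iota X_n=(-1)^nX_n$. So its points are symmetric with respect to the
real axis. If $n\geq2$, or if $n=1$ and (c) does not occur, they lie in the strip
$|\im x|<\pi/2$, and $X_n=0$ by Lemma~\ref{null}.

If (c) occurs, put $T_b=X_1/(i\kappa_1R_{b1}(id/2))$. As $R_{b1}(id/2)$ is real,
$T_b$ satisfies (F1). A neutral background multiplies $\Phi$ by a scalar function.
The pole being simple, it multiplies the residue by a scalar too, and this scalar
can be read off the top part. This gives (F2).
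\end{proof}

\begin{prop}\label{fund}
For every node $a$ there is a multiple $T_a$ of a derived field which satisfies
{\em(F1)} and {\em(F2)}.
\end{prop}

\begin{proof}
Put $u=u_1$ and
\begin{equation}\label{lambda}
\Lambda_j=Y_j[(j-1)u]\,Y_{j-1}[ju]^{-1},\qquad Y_0=1.
\end{equation}
Let $K=\ell-1,\ell,\ell,2,3$ in the types $B_\ell,C_\ell,\At,G_2,F_4$,
respectively. By Appendix A, $T_1$ is the sum of $\Lambda_1,\ldots,\Lambda_K$ and
of terms whose depths all exceed $(K-1)u$. Lemma~\ref{fusion} applies with
$d=2su$, $1\leq s\leq K-1$. It shows that $T_1(\theta)*T_1$ has a simple pole at
$\theta=2iu$, and no poles at $4iu,\ldots,2(K-1)iu$.

It follows that for $2\leq a\leq K$ the family
$$
\prod_{j=1}^{a-1}(-i)(\theta_j-\theta_{j+1}-2iu)\cdot
T_1(\theta_1)*\cdots*T_1(\theta_a)
$$
is holomorphic at $\theta_j=i(a+1-2j)u$. Its value $X_a$ at this point is a
derived field. It is invariant under $\iota$, and a neutral background multiplies
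it by a scalar.

We show by induction that $X_a$ is a non-zero real multiple of a field $T_a$
satisfying (F1). Up to a non-zero factor in $i\R$, it is the residue at $\zeta=0$
of $T_1(i(a-1)u+\zeta)*T_{a-1}(-iu)$. The terms $\Lambda_1,\ldots,\Lambda_{a-1}$
of the first factor lie above the second factor and give no pole. The term
$\Lambda_a$ gives a pole only with the top part of $T_{a-1}$, and the residue is a
non-zero imaginary multiple of $Y_a(\frac{i\pi}2)$. All other terms contribute
only points with $\im x<\pi/2$. Together with the invariance under $\iota$, this
proves (F1). Property (F2) follows as before.

In type $B_\ell$ the remaining field $T_\ell$ is basic. In type $F_4$ the
remaining field $T_4$ is given by Lemma~\ref{fusion} with $d=8\xi+6\eta$. Indeed,
the monomials of $T_1$ which have a depth at most $d/2$ are the first six in the
list \eqref{f4}. The first five are of kind (a), and the sixth is of kind (c).
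\end{proof}

\section{Form factors}

\subsection{Statement of the results}

For ${\bf a}=(a_1,\ldots,a_n)$ put
$$
\Psi_{\bf a}(\theta)=(\kappa_{a_1}\cdots\kappa_{a_n})^{-1/2}\,
T_{a_1}(\theta_1)*\cdots*T_{a_n}(\theta_n).
$$
The form factors of the {\em exponential operator} with parameter
$z\in(\C^\times)^\ell$ are $F^z_{\bf a}(\theta)=\Psi_{\bf a}(\theta)[z]$. As in
\cite{Lu2,BL}, the real exponentials of the Toda field correspond to $|z_a|=1$.
More generally, consider the backgrounds
$$
y^\lambda_a(x)=z_a\exp\sum_{|s|\leq s_0}\lambda_{a,s}e^{sx},\qquad s\in\Z.
$$
The form factors of a {\em descendant} are obtained by applying a fixed polynomial
in the $\partial/\partial\lambda_{a,s}$ to $\Psi_{\bf a}(\theta)[y^\lambda]$ at
$\lambda=0$; cf.\ \cite{FL}.

These functions obey the usual equations \cite{Sm}. The exchange relation is
\eqref{exch}. Cyclicity follows from $R_{ab}(x+2\pi i)=R_{ba}(-x)$. The kinematic
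pole comes from the top and bottom parts, through \eqref{kappa}.

Let $\HH$ be the space of particles,
$$
\HH=\bigoplus_{n\geq0}\bigoplus_{a_1,\ldots,a_n}
L^2\Big(\{\theta_1>\cdots>\theta_n\},\,\prod_j\frac{d\theta_j}{2\pi}\Big),
$$
with the vacuum $\Omega$, the energy $H=\sum M_{a_j}\cosh\theta_j$ and the
momentum $P=\sum M_{a_j}\sinh\theta_j$. Let $\Pi_E$ denote multiplication by the
characteristic function of the set $H\leq E$. By \eqref{exch}, the modulus of a
form factor is symmetric in the particles. So the series \eqref{series} equals
$\|e^{-tH/2}F\|^2$.

\begin{thm}\label{two}
Let $F$ be the collection of form factors of an exponential operator or of a
descendant, with any $z\in(\C^\times)^\ell$. There are constants $C$ and $p$ such
that
$$
\|\Pi_EF\|^2\leq C(1+E)^p\qquad\text{for all }E\geq0.
$$
Consequently, the series \eqref{series} converges for every $t>0$, and its sum is
$O(t^{-p})$ as $t\to0$.
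\end{thm}

Let $\DD\subset\HH$ consist of the vectors with finitely many non-zero components,
each of them smooth with compact support in the open chamber
$\theta_1>\cdots>\theta_n$. The general matrix elements of an operator are
obtained from its form factors by the crossing formula, recalled in \eqref{cross}
below. They define a sesquilinear form $\OO_z$ on $\DD$.

\begin{thm}\label{energy}
There is a number $p$ such that the forms $(1+H)^{-p}\OO_z(1+H)^{-p}$ with
$|z_a|=1$ extend to uniformly bounded operators on $\HH$.
\end{thm}

\begin{cor}
Let $P_n$ be the projection onto the $n$--particle space, and let
$U_j=e^{-t_jH+ix_jP}$ with $t_j>0$ and $x_j\in\R$. For real exponentials
$\OO_0,\ldots,\OO_s$, the multipoint series
$$
\sum_{n_1,\ldots,n_s\geq0}
\langle\Omega,\OO_0\,U_1P_{n_1}\OO_1\cdots U_sP_{n_s}\OO_s\,\Omega\rangle
$$
converges absolutely, and its sum is at most $C^{s+1}\prod_j(1+t_j^{-2p})$ in
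modulus.
\end{cor}

This follows from Theorem~\ref{energy} and the bound
$$
\|(1+H)^{2p}U_jP_n\|\leq C(1+t_j^{-2p})\,e^{-ct_jn},
$$
after increasing $p$ by $1/2$ to account for the sum over $n$.

\subsection{The isometry}

The points of $\Psi_{\bf a}(\theta)$ with $\im x=\pm\pi/2$ come from the top and
bottom parts, and no derivatives occur at them. For small $\tau>0$ define
$J_{y,\tau}\Psi_{\bf a}(\theta)$ in the same way as $J_y$, but with the vectors
$\phi_{a,\theta_j\pm i\pi/2}$ replaced by $\phi_{a,\theta_j\pm i(\pi/2-\tau)}$.
For $g\in\DD$ put
$$
V_yg=\lim_{\tau\to0}\sum_{n,{\bf a}}\int g_{\bf a}(\theta)\,
J_{y,\tau}\Psi_{\bf a}(\theta)\prod_j\frac{d\theta_j}{2\pi}.
$$

\begin{prop}\label{iso}
This limit exists in $\FF$. If $z$ is constant and $|z_a|=1$, then
$\langle g,\OO_zg'\rangle=\langle V_zg,V_zg'\rangle$. The map $V_{\zid}$ is an
isometry.
\end{prop}

\begin{proof}
Consider the kernel
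$\langle J_{y,\tau}\Psi_{\bf a}(\theta),J_{y,\tau'}\Psi_{\bf b}(\theta')\rangle$
near a pair of points of the open chambers. It is smooth up to $\tau=\tau'=0$,
except for the factors
$$
R_{aa}\big(\pm(\theta_j-\theta'_l)+i(\tau+\tau')\big)^{-1},\qquad a=a_j=b_l.
$$
The sign $+$ occurs when the $j$th and $l$th fields both contribute their top
parts, and the sign $-$ when both contribute their bottom parts. The $\theta_j$
are distinct, and so are the $\theta'_l$. Hence the pairs $(j,l)$ for which such a
factor is singular near the given point are disjoint, and the differences
$w=\theta_j-\theta'_l$ are independent coordinates. So the kernel converges as a
distribution when $\tau,\tau'\to0$, and $V_yg$ exists.

Now let $y=z$. By \eqref{kappa}, the singular factors tend to
$i\kappa_a/(w+i0)$ and $-i\kappa_a/(w-i0)$, up to smooth factors equal to $1$ at
$w=0$. In the first of them substitute
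$$
\frac{i\kappa_a}{w+i0}=\frac{i\kappa_a}{w-i0}+2\pi\kappa_a\delta(w).
$$
By \eqref{gram}, the terms without delta-functions add up to the boundary value of
the form factor
$F^z(\theta_n+i\pi,\ldots,\theta_1+i\pi,\theta'_1,\ldots,\theta'_{n'})$.

On the support of $\delta(w)$ the two top parts give the factors $Y_a(x)^{-1}$ and
$Y_a(x)$ with the same point $x$. Their contractions with any other field cancel,
unless that field stands between them. In that case they multiply its background
by a neutral one, which by (F2) produces a scalar factor $\Sm^{\pm1}$. The
limiting kernel is therefore
\begin{equation}\label{cross}
\sum_Q\ s_Q\prod_{(j,l)\in Q}2\pi\,\delta_{a_jb_l}\,\delta(\theta_j-\theta'_l)
\cdot F^z\big((\theta_j+i\pi-i0)_{j\notin Q},(\theta'_l)_{l\notin Q}\big).
\end{equation}
Here $Q$ runs over the partial matchings of the two sets of particles, and the
$\theta_j$ are written in reverse order. The factor $s_Q$ is the product of the
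$S$--matrices needed to bring the matched particles together. This is the crossing
formula \cite{Sm} which defines $\OO_z$.

For $z=\zid$, Proposition~\ref{vanish} kills every term of \eqref{cross} in which
some particle is unmatched. Since both sets of rapidities are ordered, only the
matching $j\leftrightarrow j$ with ${\bf a}={\bf b}$ remains. For this matching
all fields contribute their top parts. The factors
$|R_{a_ja_l}(\theta_j-\theta_l)|^2$ from the two products then cancel against the
contractions between them, so that $s_Q=1$. Thus the kernel is that of the
identity operator.
\end{proof}

Let $f$ be admissible and let $h$ be the corresponding vector. By \eqref{coh},
$\langle\Exp h,V_{\zid}g\rangle$ is the integral of $g$ against
$\Psi[\zid e^f]$. Proposition~\ref{iso} gives Bessel's inequality
\begin{equation}\label{bessel}
\big\|\Psi[\zid e^f]\big\|^2_{\HH}\leq e^{\|h\|^2}.
\end{equation}

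\section{Proof of the main theorems}

Constants are not admissible, so \eqref{bessel} does not apply to the form factors
directly. However, on a bounded region a constant can be approximated by an
admissible function of small norm with extreme accuracy. A very rough estimate of
the error will then be enough.

\subsection{A rough estimate}

\begin{lem}\label{reg}
The product of any part of $T_a(\theta)$ and any part of $T_b$ is holomorphic at
$\theta=0$.
\end{lem}

\begin{proof}
By \eqref{bessel}, the function $(T_a(\theta_1)*T_b(\theta_2))[\zid e^f]$ is
square integrable over $\theta_1>\theta_2$. So it has no pole on the diagonal.
This holds for all admissible $f$, hence $T_a(\theta)*T_b$ is holomorphic at
$\theta=0$.

If one of the two parts is a top or a bottom part, then in one of the two orders
all contractions are taken in the region $0\leq\im x\leq\pi$. They are
holomorphic there, because those with $\im x=0$ have exponent $+1$. The other
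order is covered by \eqref{exch}. The case of two interior parts follows by
subtraction.
\end{proof}

For $N\geq2$ let $\DD_N\subset\DD$ consist of the vectors supported on $n\leq N$
and $|\theta_j|\leq\log N$. The range of $\Pi_E$ lies in the closure of $\DD_N$
for some $N\leq C(1+E)$. Put
$$
D_N=\{x:\ |\re x|\leq\log N+2,\ |\im x|\leq3\pi/4\}.
$$

\begin{lem}\label{rough}
Suppose that $\log y_a$ and $f_a$ are holomorphic on $D_N$, with
$|\log y_a|\leq L$ and $|f_a|\leq\varepsilon$. Then for $g\in\DD_N$
$$
\|V_{ye^f}g-V_yg\|\leq\varepsilon\,e^{CN^3+CN(L+\varepsilon)}\|g\|.
$$
\end{lem}

\begin{proof}
It is enough to prove that
\begin{equation}\label{crude}
\|V_yg\|\leq e^{CN^3+CNL}\|g\|.
\end{equation}
The lemma then follows from the triangle inequality if $\varepsilon\geq1$. If
$\varepsilon<1$, it follows from the Schwarz lemma for
$\lambda\mapsto V_{ye^{\lambda f}}g$ in the disc $|\lambda|\leq1/\varepsilon$.

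At the cost of a factor $C^N$ we may fix $n$, the labels ${\bf a}$, and the part
contributed by each field. Group the particles which contribute top parts
according to their labels, and do the same for the bottom parts. The kernel
considered in the proof of Proposition~\ref{iso}, with $\tau'=\tau$, can be
written as
\begin{equation}\label{cauchy}
G_\tau(\theta,\theta')\prod_{\text{groups}}
\frac{\prod_{j<l}(\theta_j-\theta_l)(\theta'_l-\theta'_j)}
{\prod_{j,l}(\theta_j-\theta'_l\pm2i\tau)}.
\end{equation}
By \eqref{kappa}, Lemma~\ref{reg} and the last paragraph of Sect.~2, the function
$G_\tau$ is holomorphic when each variable lies within $3\rho$ of the interval
$[-\log N-1,\log N+1]$. Here $\rho>0$ does not depend on $n$, since only finitely
many functions of two rapidities are involved. We take $\rho$ so small that in
this region the individual contractions within each product have zeros and poles
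only at $\theta_j=\theta_l$ or $\theta'_j=\theta'_l$.

We claim that $|G_\tau|\leq e^{CN^3+CNL}$ within distance $\rho$ of the interval.
Replace $\theta_j$ by $\theta_j+j\lambda$. Two rapidities coincide for at most
$n^2/2$ values of $\lambda$. So there is a circle
$|\lambda|=\text{const}\leq\rho/n$ on which all differences of the rapidities are
at least $cn^{-3}$ in modulus. Do the same for $\theta'$. By the maximum
principle, it suffices to estimate $G_\tau$ on these circles.

Write the derivatives which occur in the interior parts as Cauchy integrals over
circles of radius $c'n^{-3}$. Then $G_\tau$ is a sum of at most $C^n$ averages of
products. Each product has $O(n^2)$ factors bounded by $CN^C$ and $O(n)$ factors
bounded by $e^L$. The claim follows.

Multiply $G_\tau$ in each variable by a smooth cutoff equal to $1$ on
$[-\log N,\log N]$. By the Cauchy estimates, the Fourier transform of the result
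has $L^1$--norm at most $e^{CN^3+CNL}$. Hence multiplication of a kernel by
$G_\tau$ increases its operator norm by at most this factor.

Finally, the product in \eqref{cauchy} is a product of Cauchy determinants. It
expands into at most $n!$ terms. Up to a permutation, each is a tensor product of
kernels $(\theta-\theta'\pm2i\tau)^{-1}$ and of kernels $1$ on
$[-\log N,\log N]$. These have norms at most $2\pi$ and $2\log N$. This proves
\eqref{crude}.
\end{proof}

\subsection{The cutoff}

Put $\omega(x)=\exp(-\cosh(x/2))$, $\Lambda=9\log N+2$, and
$$
\chi(x)=\int_{-\Lambda}^\Lambda\omega(x-s)\,ds\Big/\int_\R\omega(s)\,ds.
$$
In the strip $|\im x|\leq3\pi/4$ we have
$|\omega(x)|\leq\exp(-ce^{|\re x|/2})$, and $\int_\R\omega(x-s)ds$ does not depend
on $x$. Therefore $|\chi|\leq C$ in this strip,
\begin{equation}\label{tail}
|\chi(x)|\leq C\exp\big(-ce^{(|\re x|-\Lambda)/2}\big)\quad
\text{for }|\re x|\geq\Lambda,
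\end{equation}
and
\begin{equation}\label{close}
|\chi-1|\leq Ce^{-cN^4}\quad\text{on }D_N.
\end{equation}

\subsection{Proof of Theorem \ref{two}}

Write $y^\lambda=\zid e^{\psi}$, where each $\psi_a$ is a constant plus
$\sum_s\lambda_{a,s}e^{sx}$. Assume that $|\lambda_{a,s}|\leq e^{-s_0\Lambda}$, so
that $|\psi|\leq C$ for $|\re x|\leq\Lambda$. By \eqref{tail}, the function
$\psi\chi$ is admissible, and \eqref{hnorm} gives $\|h\|^2\leq C\Lambda$. So
\eqref{bessel} implies
$$
\big\|\Psi[\zid e^{\psi\chi}]\big\|\leq CN^C.
$$

The inner product of $V_yg$ with the Fock vacuum is the integral of $g$ against
$\Psi[y]$. Hence Lemma~\ref{rough} and \eqref{close} give
$$
\big\|\Pi_E\big(\Psi[y^\lambda]-\Psi[\zid e^{\psi\chi}]\big)\big\|
\leq Ce^{CN^3-cN^4}\leq C,
$$
with $N\leq C(1+E)$ chosen as above. Thus $\|\Pi_E\Psi[y^\lambda]\|\leq CN^C$. For
$\lambda=0$ this is the assertion for exponential operators.

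The bound holds on a polydisc in $\lambda$ whose radius is at least
$cN^{-9s_0}$. The Cauchy estimates therefore give a polynomial bound for each
derivative at $\lambda=0$, which covers the descendants.

The last statement of the theorem follows from the identity
$$
\|e^{-tH/2}F\|^2=t\int_0^\infty e^{-tE}\|\Pi_EF\|^2dE.\qquad\qed
$$

\subsection{Proof of Theorem \ref{energy}}

For $\zeta\in\C^\ell$ let $h_\zeta\in\h$ correspond to the admissible function
$\zeta\chi$. These vectors form an $\ell$--dimensional subspace $\h_0$. Since
$\Gamma$ is real and symmetric, $\|h_\zeta\|^2=\zeta^*B\zeta$ for a real symmetric
matrix $B$. We have $B\leq C\Lambda$ by \eqref{hnorm}, and $B\geq c$ because
$\Gamma$ is bounded. Let $\mu$ be the Gaussian probability measure on $\C^\ell$
with density proportional to $e^{-\zeta^*B\zeta}$.

The space $\FF$ is the tensor product of the Fock spaces over $\h_0$ and
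$\h_0^\perp$. Let $P_\perp$ be the projection onto the Fock space over
$\h_0^\perp$. By \eqref{coh}, the partial inner product of $\Exp h_\zeta$ with
$V_zg$ is $P_\perp V_{ze^{\zeta\chi}}g$. The resolution of the identity by
coherent vectors gives
$$
\|V_zg\|^2=\int\|P_\perp V_{ze^{\zeta\chi}}g\|^2d\mu(\zeta).
$$

Let $|z_a|=1$ and $g\in\DD_N$, and put
$$
I(z)=\int\|P_\perp V_{ze^\zeta}g\|^2d\mu(\zeta).
$$
Since $B\geq c$, we have $\int e^{CN|\zeta|}d\mu\leq e^{C'N^2}$. So
Lemma~\ref{rough} and \eqref{close} imply
\begin{equation}\label{compare}
\big|\,\|V_zg\|-I(z)^{1/2}\big|\leq Ce^{CN^3-cN^4}\|g\|\leq C\|g\|.
\end{equation}

The integrand of $I(z)$ is periodic in $\im\zeta$, and a change of $z$ amounts to
a translation of $\im\zeta$. As $B$ is real, $\re\zeta$ and $\im\zeta$ are
independent under $\mu$. The density of $\alpha=\im\zeta$ modulo $2\pi\Z^\ell$ is
proportional to
$$
\sum_{\nu\in\Z^\ell}\exp\big(-(\alpha+2\pi\nu)^TB(\alpha+2\pi\nu)\big),
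$$
and this sum lies between $e^{-C\Lambda}$ and $C$. Hence
$I(z)\leq Ce^{C\Lambda}I(\zid)$.

By Proposition~\ref{iso} and \eqref{compare}, $I(\zid)\leq C\|g\|^2$. Using
\eqref{compare} once more, we find that $\|V_zg\|\leq CN^C\|g\|$ on $\DD_N$,
uniformly in $z$. A smooth dyadic decomposition in the energy shows that
$V_z(1+H)^{-p}$ is uniformly bounded for large $p$. Since $\OO_z=V_z^*V_z$ as a
form, the theorem is proved.\qed

\section*{Appendix A. The basic fields}

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The fields $T_1$ of types $B_\ell$, $C_\ell$ and $\At$ are those of \cite{FR},
written in our variables; the case $A_2^{(2)}$ is due to \cite{BL}. For spinor and
exceptional fields see \cite{BP,As}. We claim no novelty for the formulas, and we
verify here what is used above.

\subsection*{A.1. Formulas}

We keep the notation $u=u_1$ and \eqref{lambda}. We write $A_b[d]$ for
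$A_b(\frac{i\pi}2-id)$, and $a_{j,l}$ for $Y_a[j\xi+l\eta]$. Let $S$ be the
function $S_a$ for a node with $r_a=1$, and put
$$
c_1=S\big(i(3\xi+\eta)\big),\qquad c_2=S\big(i(5\xi+3\eta)\big),\qquad
c_3=\frac{\sin\frac12(\eta-\xi)}{\sin\frac12(\eta+\xi)}.
$$
These numbers are real, and they are finite in the types in which they are used.
In all types $T_1=X+X_0+\iota X$, where $X$ and $X_0=\iota X_0$ are as follows.

\medskip\noindent{\bf $C_\ell$ series.}
$X=\Lambda_1+\cdots+\Lambda_\ell$ and $X_0=0$.

\medskip\noindent{\bf $\At$ series.}
$X=\Lambda_1+\cdots+\Lambda_\ell$ and
$X_0=c_3\,Y_\ell[\ell u]\,Y_\ell[(\ell+1)u]^{-1}$.

\medskip\noindent{\bf $B_\ell$ series.}
\begin{align*}
X&=\Lambda_1+\cdots+\Lambda_{\ell-1}
+Y_\ell[(\ell-1)u-\xi]\,Y_\ell[(\ell-1)u+\xi]\,Y_{\ell-1}[\ell u]^{-1},\\
X_0&=c_1\,Y_\ell[(\ell-1)u-\xi]\,Y_\ell[(\ell+1)u-\xi]^{-1}.
\end{align*}

\medskip\noindent{\bf Type $G_2$.} Here $\pi=12\xi+6\eta$, and
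$$
X=1_{0,0}+2_{1,1}1_{2,2}^{-1}+1_{4,2}1_{6,2}2_{7,3}^{-1},\qquad
X_0=c_1\,1_{4,2}1_{8,4}^{-1}.
$$

\medskip\noindent{\bf Type $F_4$.} Here $\pi=18\xi+12\eta$, and $X$ is the sum of
the twelve monomials
\begin{equation}\label{f4}
\begin{array}{lll}
1_{0,0},&2_{1,1}1_{2,2}^{-1},&3_{2,2}2_{3,3}^{-1},\\[3pt]
4_{4,3}2_{5,3}3_{6,4}^{-1},&4_{4,3}1_{6,4}2_{7,5}^{-1},&4_{4,3}1_{8,6}^{-1},\\[3pt]
2_{5,3}4_{8,5}^{-1},&1_{6,4}3_{6,4}2_{7,5}^{-1}4_{8,5}^{-1},&
3_{6,4}4_{8,5}^{-1}1_{8,6}^{-1},\\[3pt]
1_{6,4}2_{9,5}3_{10,6}^{-1},\quad&2_{7,5}2_{9,5}1_{8,6}^{-1}3_{10,6}^{-1},\quad&
1_{6,4}1_{10,6}2_{11,7}^{-1},
\end{array}
\end{equation}
listed row by row. Finally,
$$
X_0=c_1\,2_{7,5}1_{10,6}1_{8,6}^{-1}2_{11,7}^{-1}+c_2\,1_{6,4}1_{12,8}^{-1}.
$$

\medskip\noindent{\bf The spinor field of type $B_\ell$.}
Give the box $(j,l)$, $1\leq j\leq l\leq\ell$, the node $b=\ell-l+j$ and the depth
$d=(j+l-1)u-\xi$. Put
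$$
T_\ell=\sum_\nu Y_\ell[0]\prod_{(j,l)\in\nu}A_b[d]^{-1},
$$
where $\nu$ runs over the shifted Young diagrams in this staircase. By induction
on the number of boxes, the monomial of $\nu$ is the product of $Y_b[d-u_b]$ over
its addable boxes and of $Y_b[d+u_b]^{-1}$ over its removable boxes. Each node
occurs in it at most once. The map $\iota$ corresponds to taking the complement of
$\nu$ and reflecting it by $(j,l)\mapsto(\ell+1-l,\ell+1-j)$.

\subsection*{A.2. Proof of Lemma \ref{screen}}

Fix a node $a$, and write $Y=Y_a$, $\bar Y[d]=Y_a[d+2u_a]^{-1}$. Inspection of the
formulas shows that the terms which contain $Y_a^{\pm1}$ split into blocks of four
kinds. We display only the factors with the node $a$.
\begin{enumerate}
\item[(i)] $Y[d]+\bar Y[d]$.
\item[(ii)] $Y[d]Y[d']+c_1Y[d]\bar Y[d']+\bar Y[d]\bar Y[d']$, where $d'=d+2\xi$.
This occurs once in each of the types $B_\ell$, $G_2$, $F_4$, for $a=\ell,1,2$,
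respectively.
\item[(iii)] $Y[d]Y[d']+c_1\bar Y[d]Y[d']+c_2Y[d]\bar Y[d']+\bar Y[d]\bar Y[d']$,
where $d'=d+4\xi+2\eta$. This occurs once in type $F_4$, for $a=1$.
\item[(iv)] $Y[d]+c_3Y[d+u]\bar Y[d]+\bar Y[d+u]$. This occurs once in type $\At$,
for $a=\ell$.
\end{enumerate}
Within a block, the terms are joined by steps $m\mapsto m'=mA_a(w)^{-1}$, which
replace a factor $Y_a(w+iu_a)$ by $Y_a(w-iu_a)^{-1}$. Every monomial other than
the top one has a factor with a negative exponent, so it is reached from the top
by such steps. This gives the description of basic fields used in Sect.~2.2.

For such a step, the function $\sigma_a(w+iu_a-\gamma)$ has a pole at
$\gamma=w+i\eta$, and $\sigma_a(w-iu_a-\gamma)^{-1}$ has a pole at
$\gamma=w-i\eta$ with the opposite residue. In the blocks (i)--(iii) the remaining
factors $Y_a(x)^e$ are common to $m$ and $m'$. So the two residues in
Lemma~\ref{screen} are opposite precisely when
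$$
c_{m'}/c_m=\prod S_a(x-w)^e.
$$
This holds for each step, by the definition of $c_1$ and $c_2$.

In the block (iv), the middle monomial has two poles, which are distinct for
$\xi\neq\eta$. At each of them the other factor $\sigma_a^{\pm1}$ takes the value
$c_3^{-1}$. So the residues are opposite in this case too.

It remains to see that every pole belongs to a step. This is clear except in the
block (ii). There the first and the last monomial have only one pole each, since
the second pole is cancelled by a zero of the neighboring factor.\qed

\begin{thebibliography}{DGZ}

\bibitem[AFZ]{AFZ} A.E.~Arinshtein, V.A.~Fateev, A.B.~Zamolodchikov, {\em Quantum
$S$--matrix of the $(1+1)$--dimensional Todd chain}, Phys. Lett. {\bf B87} (1979)
389--392.

\bibitem[As]{As} H.~Assakaf, {\em Fundamental fields in the deformed
$W$--algebras}, arXiv:2604.09471.

\bibitem[BP]{BP} P.~Bouwknegt, K.~Pilch, {\em On deformed $\W$--algebras and
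quantum affine algebras}, Adv. Theor. Math. Phys. {\bf 2} (1998) 357--397.

\bibitem[BL]{BL} V.~Brazhnikov, S.~Lukyanov, {\em Angular quantization and form
factors in massive integrable models}, Nucl. Phys. {\bf B512} (1998) 616--636.

\bibitem[CDS]{CDS} E.~Corrigan, P.~Dorey, R.~Sasaki, {\em On a generalised
bootstrap principle}, Nucl. Phys. {\bf B408} (1993) 579--599.

\bibitem[DGZ]{DGZ} G.~Delius, M.~Grisaru, D.~Zanon, {\em Exact $S$--matrices for
nonsimply-laced affine Toda theories}, Nucl. Phys. {\bf B382} (1992) 365--406.

\bibitem[FL]{FL} B.~Feigin, M.~Lashkevich, {\em Form factors of descendant
operators: free field construction and reflection relations}, J. Phys. {\bf A42}
(2009) 304014.

\bibitem[FR]{FR} E.~Frenkel, N.~Reshetikhin, {\em Deformations of $\W$--algebras
associated to simple Lie algebras}, Comm. Math. Phys. {\bf 197} (1998) 1--32.

\bibitem[JM]{JM} M.~Jimbo, T.~Miwa, {\em Algebraic analysis of solvable lattice
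models}, CBMS Regional Conference Series {\bf 85}, AMS, 1995.

\bibitem[Ko]{Ko} K.K.~Kozlowski, {\em On convergence of form factor expansions in
the infinite volume quantum Sinh-Gordon model in $1+1$ dimensions}, Invent. Math.
{\bf 233} (2023); arXiv:2007.01740.

\bibitem[LP]{LP} M.~Lashkevich, Ya.~Pugai, {\em On form factors and Macdonald
polynomials}, JHEP {\bf 09} (2013) 095.

\bibitem[Le]{Le} G.~Lechner, {\em Construction of quantum field theories with
factorizing $S$--matrices}, Comm. Math. Phys. {\bf 277} (2008) 821--860.

\bibitem[Lu1]{Lu1} S.~Lukyanov, {\em Free field representation for massive
integrable models}, Comm. Math. Phys. {\bf 167} (1995) 183--226.

\bibitem[Lu2]{Lu2} S.~Lukyanov, {\em Form factors of exponential fields in the
affine $A^{(1)}_{N-1}$ Toda model}, Phys. Lett. {\bf B408} (1997) 192--200.

\bibitem[O]{O} T.~Oota, {\em $q$--deformed Coxeter element in non-simply laced
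affine Toda field theories}, Nucl. Phys. {\bf B504} (1997) 738--752.

\bibitem[Sm]{Sm} F.A.~Smirnov, {\em Form factors in completely integrable models
of quantum field theory}, World Scientific, 1992.

\end{thebibliography}

\end{document}
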